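\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section} \numberwithin{thm}{section} \numberwithin{lem}{section}

\newcommand{\Av}{\mathcal{A}}
\newcommand{\Ker}{\mathcal{K}}
\newcommand{\Mo}{\mathcal{M}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\btau}{{\boldsymbol\tau}}
\newcommand{\bfu}{{\boldsymbol u}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The zeta function on vertical progressions]{Non-vanishing and the fourth moment of the Riemann zeta function on vertical arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the Riemann zeta function is non-zero at asymptotically at least half of the points of any arithmetic progression on the critical line. The previous unconditional proportion was one third, and one half was known under the Riemann hypothesis. We also obtain an asymptotic formula for the fourth moment of zeta along every such progression.
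\end{abstract}
\maketitle

\section{Introduction}
The positive ordinates of the zeros of the Riemann zeta function are conjectured to be linearly independent over $\mathbb{Q}$, and so an arithmetic progression should contain almost none of them. Fix $\alpha>0$ and $\beta\in\mathbb{R}$, write $t_n=\alpha n+\beta$, and put
$$P_{\alpha,\beta}(N)=\frac1N\,\#\big\{N\le n\le 2N:\ \zeta(1/2+it_n)\neq0\big\}.$$
Martin and Ng \cite{MN} proved that $P_{\alpha,\beta}(N)\gg 1/\log N$. Li and Radziwi\l\l\ \cite{LR} then obtained $P_{\alpha,\beta}(N)\ge 1/3+o(1)$, and described this constant as the limit of the available technology. Under the Riemann hypothesis, Ford, Soundararajan and Zaharescu \cite{FSZ} had shown that $P_{\alpha,\beta}(N)\ge1/2+o(1)$. Our first theorem removes the hypothesis from their result.

\begin{thm}\label{thm1}
For all $\alpha>0$ and $\beta\in\mathbb{R}$ one has $P_{\alpha,\beta}(N)\ge \frac12+o(1)$ as $N\to\infty$.
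\end{thm}

The expected proportion is of course $1$, and our method does not go beyond $1/2$.

Results of this kind rest on discrete moments. The second moment of $\zeta(1/2+it_n)$ was evaluated in \cite{LR}, and it has been studied further by Kobayashi \cite{Ko}. Good \cite{Go} evaluated the fourth moment along progressions to the right of the critical line. On the line itself we know of no earlier analogue of Ingham's formula \cite{In} for the continuous fourth moment. To state one, let $\mathcal{Q}$ be the set of pairs of coprime positive integers $(a,b)$ such that $a/b=e^{2\pi\ell/\alpha}$ for some $\ell\in\mathbb{Z}$, and define
\begin{equation}\label{sing}
\mathfrak{S}(\alpha,\beta)=\sum_{(a,b)\in\mathcal{Q}}\frac{(a/b)^{i\beta}}{\sqrt{ab}}\prod_{p^k\|ab}\Big(1+k\,\frac{p-1}{p+1}\Big).
\end{equation}
The fractions $a/b$ that occur form a cyclic group, so the series converges absolutely.

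\begin{thm}\label{thm2}
For all $\alpha>0$ and $\beta\in\mathbb{R}$ one has, as $N\to\infty$,
$$\sum_{1\le n\le N}|\zeta(1/2+it_n)|^4=\Big(\frac{\mathfrak{S}(\alpha,\beta)}{2\pi^2}+o(1)\Big)N(\log N)^4.$$
\end{thm}

No Diophantine condition is imposed on $\alpha$. If $e^{2\pi\ell/\alpha}$ is irrational for all $\ell\neq0$ then $\mathfrak{S}(\alpha,\beta)=1$. Since $e^\pi$ is transcendental, we obtain for instance
$$\sum_{n\le N}|\zeta(1/2+in)|^4\sim\frac{1}{2\pi^2}N(\log N)^4 .$$

For Theorem \ref{thm1} we use the two-piece mollifier of Michel and VanderKam \cite{MV}, which here amounts to taking the real part of the usual mollified value. Two pieces of length $N^\theta$ lead to the proportion $2\theta/(1+2\theta)$, provided that a cross term can be evaluated. For Dirichlet $L$-functions this term has been attacked with Kloosterman sums (see \cite{KMN,DP}). For Theorem \ref{thm2} we separate the longest terms of the approximate functional equation and bound them in mean square, as Heath-Brown \cite{HB} and Soundararajan \cite{So} did for Dirichlet $L$-functions. This also leaves a cross term. Writing $\zeta(s)=\chi(s)\zeta(1-s)$, both cross terms are averages over the progression of
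\begin{equation}\label{cross}
\chi(1/2+it)^2\sum_m a_m m^{it}\sum_n b_n n^{\pm it}.
\end{equation}
Stationary phase saves a power when the product of the two lengths is at most $N^{1-\eta}$. This permits $\theta<1/4$ and returns the proportion $1/3$. For longer polynomials the mean value theorem narrowly fails to save anything. Proposition \ref{prop1} saves a power, for arbitrary coefficients, when \emph{each} length is at most $N^{1-\eta}$.

The idea of its proof is as follows. A Dirichlet polynomial shorter than $N^{1-\eta}$ is almost fixed by many unitary operators which correspond to small motions of the time-frequency plane. If the average of (\ref{cross}) were large, a form of Weyl differencing would show that the first polynomial correlates with its image under an iterated commutator of these operators. We arrange that this commutator moves the frequencies $\log m$ by much more than $1/N$ but by much less than their spacing, which rules out any correlation.

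Shrinking group elements by commutators is a classical device, and one of our two cases uses the recursion from Shimizu's lemma \cite{Sh}. Kaczorowski and Perelli \cite{KP} also alternate a functional equation with the periodicity of the integers, in their proof that the Selberg class has no element of degree $1<d<2$. Stationary phase turns (\ref{cross}) into sums with square-root phases, and de Faveri and Pandey \cite{FP} have recently improved on the mean value bound for large values of such sums by a different argument.

Section \ref{sec2} collects preliminary lemmata, and Section \ref{sec3} sets up the commutators. The off-diagonal terms (\ref{cross}) are estimated in Section \ref{sec4} and the diagonal terms in Section \ref{sec5}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec6} and \ref{sec7}.

\emph{Notation}: We write $e(x)=e^{2\pi ix}$, and $d(n)$ is the divisor function. The parameter $N$ is large and real, and $T=\alpha N$. Inside averages, $\zeta$ and $\chi$ stand for $\zeta(1/2+it)$ and $\chi(1/2+it)$. Bounds involving $\varepsilon$ hold for each $\varepsilon>0$. Unless stated otherwise, implied constants may depend on $\alpha,\beta,\varepsilon$, on the fixed parameters $\theta,\eta$ and on fixed smooth functions. For operators, $O(\cdot)$ refers to the operator norm.

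\section{Preliminary lemmata}\label{sec2}
For a smooth function $W$ supported in $[1/2,3]$ we set
$$\Av_W(F)=\frac1N\sum_nW(t_n/T)F(t_n).$$
For smooth $F$, Poisson summation gives
\begin{equation}\label{poisson}
\Av_W(F)=\sum_{\ell\in\mathbb{Z}}e(-\ell\beta/\alpha)\int W(s)F(Ts)e(\ell Ts/\alpha)\,ds.
\end{equation}
Fix a smooth $\phi$ supported in $[1,2]$ with $0\le\phi\le1$, and let $I_\phi=\int\phi$. When $W$ is $W_0(s)=\phi(s-\beta/T)$ we drop the subscript, so that
$$\Av(F)=\frac1N\sum_n\phi(n/N)F(t_n),\qquad \Av(1)=I_\phi+O(1/T).$$
We also put
$$\Ker(u)=\big(1+T\operatorname{dist}(u,2\pi\alpha^{-1}\mathbb{Z})\big)^{-2}.$$

\begin{lem}\label{lemK}
For real $u$ one has $\Av_W(e^{-iut})\ll\|W\|_{C^2}\Ker(u)$. If $\mathcal{U}$ is a $\Delta$-separated subset of an interval of length $O(1)$, then
\begin{equation}\label{sep}
\sum_{u\in\mathcal{U}}\Ker(u)\ll1+(\Delta T)^{-1}.
\end{equation}
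In particular, uniformly for $Y\ge1$ and $u_0\in\mathbb{R}$,
\begin{equation}\label{dyad}
\sum_{Y\le k<2Y}\Ker(\log k-u_0)\ll1+Y/T,
\end{equation}
and for any complex numbers $c_k$ one has
\begin{equation}\label{mvt}
\Av\Big(\Big|\sum_{k\le T}c_kk^{-it}\Big|^2\Big)\ll\log T\sum_{k\le T}|c_k|^2.
\end{equation}
\end{lem}
\begin{proof}
The first bound follows on integrating by parts twice in (\ref{poisson}). An interval of length $1/T$ contains $O(1+(\Delta T)^{-1})$ points of $\mathcal{U}$, which gives (\ref{sep}) and hence (\ref{dyad}). For (\ref{mvt}), expand the square, use $2|c_jc_k|\le|c_j|^2+|c_k|^2$, and apply (\ref{dyad}).
\end{proof}

Fix a smooth function $\rho:(0,\infty)\to[0,1]$ with $\rho(u)=1$ for $u\le1/2$ and $\rho(u)+\rho(1/u)=1$. The function $G(z)=-\int_0^\infty\rho'(u)u^z\,du$ is entire and even, decays rapidly in vertical strips, and satisfies $G(0)=1$. For $c>0$ we have
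\begin{equation}\label{mellin}
\rho(u)=\frac1{2\pi i}\int_{(c)}u^{-z}G(z)\frac{dz}z .
\end{equation}
The following approximate functional equation is standard.

\begin{lem}\label{lemAFE}
Let $T/2\le t\le3T$, $T/100\le x\le T^2$ and $xy=(t/2\pi)^2$. Then
$$\zeta(1/2+it)^2=\sum_n\frac{d(n)\rho(n/x)}{n^{1/2+it}}+\chi(1/2+it)^2\sum_n\frac{d(n)\rho(n/y)}{n^{1/2-it}}+O(T^{-1/4}).$$
\end{lem}
\begin{proof}
Put $s_0=1/2+it$. The first sum equals
$$\frac1{2\pi i}\int_{(1)}\zeta(s_0+z)^2x^zG(z)\frac{dz}{z}.$$
Move the contour to $\Re z=-3/4$. The pole at $z=0$ gives $\zeta(s_0)^2$, and the pole at $z=1-s_0$ is negligible. On the new line we apply the functional equation together with
$$\chi(s_0+z)^2=\chi(s_0)^2(t/2\pi)^{-2z}+O\big(T^{1/2}(1+|z|)^2\big).$$
This follows from Stirling's formula if $|z|\le T^{1/2}$, and otherwise from $\chi(s_0+z)^2\ll(T+|z|)^{3/2}$. The error contributes $O(x^{-3/4}T^{1/2})=O(T^{-1/4})$. After the substitution $z\mapsto-z$, the remaining integral is the negative of the second term in the lemma.
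\end{proof}

For $0<\theta<1/2$ and $X=N^\theta$ we define the mollifier
\begin{equation}\label{moll}
\Mo(t)=\sum_{m\le X}\frac{\mu(m)}{m^{1/2+it}}\Big(1-\frac{\log m}{\log X}\Big).
\end{equation}
The next lemma is the only input that we take from earlier work on progressions.

\begin{lem}[Li--Radziwi\l\l]\label{lemLR}
For fixed $0<\theta<1/2$ one has $\Av(|\zeta\Mo|^2)\le1+1/\theta+o(1)$.
\end{lem}
\begin{proof}
By \cite[Theorem 3]{LR}, the sum $N\Av(|\zeta\Mo|^2)$ differs by $O(N(\log N)^{-1+\varepsilon})$ from the integral obtained on letting $n$ vary continuously. That integral is at most $(1+1/\theta+o(1))N$ by \cite{BCH}. See \cite[Section 4]{LR}.
\end{proof}

\section{Iterated commutators}\label{sec3}
Put $h=1/T$, and let $P=-ih\,d/ds$ act on $L^2(\mathbb{R},ds)$. We need only the simplest part of the semiclassical calculus (see \cite{Zw}), and we include proofs.

A \emph{symbol} is a smooth function $g(s,p)$ on $(\mathbb{R}/100\mathbb{Z})^2$. It may depend on parameters, but each of its derivatives in $(s,p)$ must be bounded uniformly in them. For $\bfu\in(\frac{2\pi}{100}\mathbb{Z})^2$ define the unitary operator
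$$(\Pi_\bfu v)(s)=e^{iu_1s+ihu_1u_2/2}v(s+hu_2).$$
If $g=\sum_\bfu\widehat g(\bfu)e^{i(u_1s+u_2p)}$, we set $\Op(g)=\sum_\bfu\widehat g(\bfu)\Pi_\bfu$. Then $\|\Op(g)\|\ll1$, and real symbols give self-adjoint operators. If $g$ depends only on $s$ then $\Op(g)$ is multiplication by $g$. If $g$ depends only on $p$ then $\Op(g)$ is the Fourier multiplier $g(P)$.

The \emph{flow} of a real symbol $g$ is the flow of $\dot s=g_p$, $\dot p=-g_s$. We say that a unitary operator $U$ \emph{quantises} a map $\Phi$ if
$$U^{-1}\Op(k)U=\Op(k\circ\Phi)+O(h)$$
for every symbol $k$. All maps below have uniformly bounded derivatives of every order. If $U_1,U_2$ quantise such maps $\Phi_1,\Phi_2$, then $U_1U_2$ quantises $\Phi_1\circ\Phi_2$.

\begin{lem}\label{lemEg}
For symbols $g$ and $k$ one has
\begin{equation}\label{calc}
\begin{split}
\Op(g)\Op(k)&=\Op(gk)+O(h),\\
\frac ih[\Op(g),\Op(k)]&=\Op(g_pk_s-g_sk_p)+O(h).
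\end{split}
\end{equation}
If $g$ is real and $|\tau|\le1$, then $\exp(-i\tau\Op(g)/h)$ quantises the time-$\tau$ flow of $g$.
\end{lem}
\begin{proof}
Both formulae follow from
$$\Pi_\bfu\Pi_{\bfu'}=e^{ih(u_2u_1'-u_1u_2')/2}\,\Pi_{\bfu+\bfu'}$$
by Taylor expansion, since the Fourier coefficients of symbols decay rapidly. Let $k_u$ be the composition of $k$ with the time-$u$ flow of $g$. By (\ref{calc}), the operator
$$e^{iu\Op(g)/h}\Op(k_{\tau-u})e^{-iu\Op(g)/h}$$
has derivative $O(h)$ with respect to $u$. Integrating from $u=0$ to $u=\tau$ proves the last claim.
\end{proof}

Fix real smooth functions $f$ and $\Psi$ of period $100$ such that
$$f(p)=e^p\quad(|p|\le20),\qquad\Psi(s)=2s\log s-2s\quad(1/5\le s\le5).$$
From now until the end of Section \ref{sec4}, the signs $\pm$ and $\mp$ are tied to the sign in (\ref{cross}). Consider the unitary groups
$$U_\tau=e^{-i\tau f(P)/h},\qquad U'_\tau=e^{i\Psi/h}\,e^{-i\tau f(\mp P)/h}\,e^{-i\Psi/h}.$$
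By Lemma \ref{lemEg}, multiplication by $e^{i\Psi/h}$ quantises the area-preserving shear $(s,p)\mapsto(s,p+\Psi'(s))$. Hence for $|\tau|\le1$ the operators $U_\tau$ and $U'_\tau$ quantise the flows $\varphi_\tau$ and $\varphi'_\tau$ of
$$E(s,p)=f(p)\qquad\text{and}\qquad F(s,p)=f\big(\mp(p-\Psi'(s))\big)$$
respectively. In a neighbourhood of the rectangle $\mathcal{R}=[1/4,4]\times[-5,6]$ we have $E=e^p$ and $F=(s^2e^{-p})^{\pm1}$.

Given $r\ge1$ and $\btau=(\tau_0,\dots,\tau_r)\in[-1,1]^{r+1}$, define for $1\le j\le r$
\begin{equation}\label{words}
\begin{aligned}
V_0&=U'_{\tau_0},&\qquad V_j&=V_{j-1}^{-1}U_{\tau_j}V_{j-1}U_{-\tau_j},\\
\Phi_0&=\varphi'_{\tau_0},&\qquad\Phi_j&=\Phi_{j-1}^{-1}\circ\varphi_{\tau_j}\circ\Phi_{j-1}\circ\varphi_{-\tau_j}.
\end{aligned}
\end{equation}
Then $V_r$ quantises $\Phi_r$, with implied constants depending on $r$. The next lemma measures how far $\Phi_r$ moves the frequency variable.

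\begin{lem}\label{lemcl}
For each $r\ge1$ there are positive integers $\nu_0,\dots,\nu_r$ and a smooth function $D(\btau;s,p)$, defined for small $\btau$ and for $(s,p)$ near $\mathcal{R}$, such that there
$$E\circ\Phi_r-E=\tau_0^{\nu_0}\cdots\tau_r^{\nu_r}D\qquad\text{and}\qquad|D|\gg_r1.$$
\end{lem}
\begin{proof}
By compactness it suffices to prove the identity with $D(\mathbf{0};\cdot)$ nowhere zero. For small $\btau$ all the trajectories involved stay in the region where $E$ and $F$ are given by the explicit formulae above.

\emph{The lower sign.} Use the coordinates $z=(x,y)=(e^p,se^{-p})$. Then $E=x$ and $\varphi_\tau(x,y)=(x,y+\tau)$. The vector field $Z$ of the flow of $F=e^ps^{-2}$ has $x$-component $2x^{-1}y^{-3}$. We claim that
$$\Phi_j(z)=z+\tau_0\cdots\tau_jZ_j(\btau;z),$$
where $Z_j$ is smooth and $Z_j(\mathbf{0};\cdot)=(-\partial_y)^jZ$.

This is clear for $j=0$. Assuming it for $j-1$, we have
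$$\varphi_{\tau_j}\circ\Phi_{j-1}\circ\varphi_{-\tau_j}(z)=z+\tau_0\cdots\tau_{j-1}Z_{j-1}(\btau;x,y-\tau_j)=\Phi_{j-1}(z)+\tau_0\cdots\tau_jY(\btau;z),$$
where $Y$ is smooth and $Y(\mathbf{0};\cdot)=-\partial_yZ_{j-1}(\mathbf{0};\cdot)$. Now apply $\Phi_{j-1}^{-1}$, using the integral form of the mean value theorem. The derivative of $\Phi_{j-1}^{-1}$ is the identity at $\btau=\mathbf{0}$, so the claim follows. We may therefore take every $\nu_j=1$, and
$$D(\mathbf{0};\cdot)=(r+2)!\,x^{-1}y^{-r-3}.$$

\emph{The upper sign.} Use the coordinates $(x,y)=(e^{p/2},se^{-p/2})$. Then $E=x^2$, $F=y^2$, and both flows are linear:
$$\varphi_\tau(x,y)=(x,y+\tau x),\qquad\varphi'_\tau(x,y)=(x-\tau y,y).$$
So $\Phi_j$ is given by a matrix in $\mathrm{SL}_2(\mathbb{R})$. Let $(A_j,B_j)$ be its first row. Then $(A_0,B_0)=(1,-\tau_0)$, and multiplying out (\ref{words}) gives
$$A_j=1-\tau_jA_{j-1}B_{j-1}+\tau_j^2B_{j-1}^2,\qquad B_j=-\tau_jB_{j-1}^2.$$
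Put
$$\lambda=-\tau_rB_{r-1}=\tau_r\tau_{r-1}\tau_{r-2}^2\cdots\tau_0^{2^{r-1}}.$$
We find that
$$x\circ\Phi_r=x+\lambda\big(A_{r-1}x+B_{r-1}y-\tau_rB_{r-1}x\big).$$
Squaring gives $E\circ\Phi_r-E=\lambda D$ with $D$ a polynomial and $D(\mathbf{0};\cdot)=2x^2$.
\end{proof}

We end this section with the differencing step.

\begin{lem}\label{lemW}
Let $U$ be a unitary operator, and let $u,u'$ be vectors of norm at most $1$ with $|\langle u,u'\rangle|\ge\sigma>0$. Suppose that $K\ge8\sigma^{-2}$ is an integer and that $\|U^ju'-u'\|\le\sigma/2$ for $|j|\le K$. Then $|\langle U^ju,u\rangle|\ge\sigma^2/8$ for some $1\le j<K$.
\end{lem}
\begin{proof}
Each $\langle U^ju,u'\rangle$ with $1\le j\le K$ is within $\sigma/2$ of $\langle u,u'\rangle$. Hence
$$\frac{K^2\sigma^2}4\le\Big\|\sum_{j=1}^KU^ju\Big\|^2\le K+K^2\max_{1\le j<K}|\langle U^ju,u\rangle|,$$
and the lemma follows.
\end{proof}

\section{Off-diagonal contribution}\label{sec4}
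We first show that a short Dirichlet polynomial is almost annihilated by any multiplier that vanishes at its frequencies.

\begin{lem}\label{lemmult}
Let $W$ be supported in a fixed compact set, with $\|W\|_{C^3}\ll1$. Let the real numbers $p_m$ be $h$-separated, let $\sum|a_m|^2\le1$, and put
$$v(s)=W(s)\sum_ma_me^{ip_ms/h}.$$
Then $\|v\|\ll1$. If $g$ is bounded, has Lipschitz constant $L$ and vanishes at every $p_m$, then $\|g(P)v\|\ll hL$.
\end{lem}
\begin{proof}
With $\widehat v(\omega)=\int v(s)e^{-i\omega s}ds$ we have $\widehat v(\omega)=\sum a_m\widehat W(\omega-p_m/h)$, where $\widehat W(\omega)\ll(1+|\omega|)^{-3}$. The operator $g(P)$ multiplies $\widehat v$ by $g(h\omega)$, and $|g(h\omega)|\le hL|\omega-p_m/h|$ for every $m$. It therefore suffices to note that
$$\sum_m|a_m|\,(1+|\omega-p_m/h|)^{-2}$$
has $L^2$-norm $O(1)$. This follows from Cauchy's inequality, since the points $p_m/h$ are $1$-separated.
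\end{proof}

\begin{prop}\label{prop1}
For every $0<\eta<1$ there is a $\delta>0$ with the following property. Let $W$ be smooth and supported in $[1/2,3]$, and let $(a_m)$, $(b_n)$ be complex sequences supported in $[1,T^{1-\eta}]$. Then, for either sign,
$$\Av_W\Big(\chi^2\sum_ma_mm^{it}\sum_nb_nn^{\pm it}\Big)\ll T^{-\delta}\|W\|_{C^3}\|a\|_2\|b\|_2.$$
\end{prop}
\begin{proof}
At the cost of a power of $\log T$ we may suppose that $M_1\le m<2M_1$ and $M_2\le n<2M_2$, where $1\le M_1,M_2\le T^{1-\eta}$. We normalise so that $\|W\|_{C^3}=\|a\|_2=\|b\|_2=1$. Thus $\sum|a_m|\sum|b_n|\ll T^{1-\eta}$.

\emph{Step 1: reduction to an inner product.} For $1/2\le s\le3$, Stirling's formula gives
$$\chi(1/2+iTs)^2=i\exp\big(-2iTs\log(T/2\pi)-iT\Psi(s)\big)+O(1/T).$$
The error term contributes $O(T^{-\eta})$. By (\ref{poisson}), the main term contributes at most $\sum_\ell|J(c_\ell)|$, where
$$c_\ell=2\pi\ell/\alpha+\log M_1\pm\log M_2-2\log(T/2\pi)$$
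and
$$J(c)=\sum_{m,n}a_mb_n\int W(s)\exp\Big(iT\Big(cs+s\log\frac m{M_1}\pm s\log\frac n{M_2}-\Psi(s)\Big)\Big)ds.$$
On the support of $W$ one has $|\log(m/M_1)\pm\log(n/M_2)-\Psi'(s)|\le3$. Two integrations by parts thus give $J(c)\ll T^{-1}c^{-2}$ for $|c|\ge4$. Only $O(1)$ of the $c_\ell$ lie in $[-4,4]$, so it remains to save a power of $T$ in $J(c)$, uniformly for $|c|\le4$.

Put
$$M=e^{-c}M_1,\qquad p_m=\log(m/M)\in[-4,5],\qquad q_n=\log(n/M_2)\in[0,1].$$
Let $W_1$ be a fixed smooth compactly supported function equal to $1$ on $[1/2,3]$, and set
$$v(s)=c_0W(s)\sum_ma_me^{ip_ms/h},\qquad w(s)=c_0e^{i\Psi(s)/h}W_1(s)\sum_n\overline{b_n}\,e^{\mp iq_ns/h}.$$
By Lemma \ref{lemmult} we can choose the constant $c_0>0$ so that $\|v\|,\|w\|\le1$. We then have $\langle v,w\rangle=c_0^2J(c)$.

If $\tau\in2\pi hM\mathbb{Z}$, then $e^{-i\tau f(p)/h}-1$ vanishes at every $p_m$, because $Mf(p_m)=m$ is an integer. Its Lipschitz constant is $O(|\tau|/h)$. Lemma \ref{lemmult}, applied to $v$ and in the same way to $e^{-i\Psi/h}w$, therefore gives
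\begin{equation}\label{inv}
\begin{aligned}
\|U_\tau v-v\|&\ll|\tau|&&\quad(\tau\in2\pi hM\mathbb{Z}),\\
\|U'_\tau w-w\|&\ll|\tau|&&\quad(\tau\in2\pi hM_2\mathbb{Z}).
\end{aligned}
\end{equation}

\emph{Step 2: differencing.} Let $r=\lceil4/\eta\rceil$. With $\nu_j$ as in Lemma \ref{lemcl}, put
$$\nu=\nu_0+\dots+\nu_r,\qquad\kappa=\frac{1-\eta/2}{\nu},\qquad\gamma=\frac{\eta}{4\nu},\qquad\delta_0=\frac{\gamma}{2^{r+2}}.$$
Since $\nu>4/\eta$, we have $\gamma<\kappa<\eta/4$. We shall show that $|\langle v,w\rangle|<T^{-\delta_0}$ for large $T$, which proves the proposition. Suppose the contrary.

Since $hM$ and $hM_2$ are $O(T^{-\eta})$, there exist $\omega\in2\pi hM\mathbb{Z}$ and $\omega'\in2\pi hM_2\mathbb{Z}$ in the interval $[T^{-\kappa-\gamma},2T^{-\kappa-\gamma}]$. Let $K=\lfloor T^\gamma\rfloor$. By (\ref{inv}),
\begin{equation}\label{inv2}
\|U_{j\omega}v-v\|+\|U'_{j\omega'}w-w\|\ll T^{-\kappa}\qquad(|j|\le K).
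\end{equation}
Define $\sigma_{-1}=T^{-\delta_0}$ and $\sigma_j=\sigma_{j-1}^2/16$, so that $\sigma_j\gg T^{-\gamma/2}$ for $j\le r$. Thus $K\ge8\sigma_{j-1}^{-2}$ and $T^{-\kappa}=o(\sigma_j)$ for $0\le j\le r$.

We claim that $\tau_0,\dots,\tau_r\in[T^{-\kappa-\gamma},2T^{-\kappa}]$ can be chosen so that the operators (\ref{words}) satisfy
\begin{equation}\label{good}
|\langle V_jv,v\rangle|\ge\sigma_j\qquad(0\le j\le r).
\end{equation}
For $j=0$, apply Lemma \ref{lemW} with $U=U'_{\omega'}$, $u=v$ and $u'=w$. Given (\ref{good}) for $j-1$, apply it with $U=U_\omega$, $u=V_{j-1}v$ and $u'=v$. This yields a multiple $\tau_j$ of $\omega$ in the required interval with
$$|\langle V_{j-1}^{-1}U_{\tau_j}V_{j-1}v,v\rangle|\ge2\sigma_j.$$
By (\ref{inv2}), replacing the first $v$ by $U_{-\tau_j}v$ changes the left side by $o(\sigma_j)$. This proves the claim.

For this choice of $\btau$, the number $\lambda=\tau_0^{\nu_0}\cdots\tau_r^{\nu_r}$ satisfies
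\begin{equation}\label{lam}
T^{-1+\eta/4}\le\lambda\ll T^{-1+\eta/2}.
\end{equation}

\emph{Step 3: the last commutator moves the frequencies.} Fix a symbol $g=g_1(s)g_2(p)$ supported in $\mathcal{R}$, with $g_1=1$ on $[1/2,3]$ and $g_2=1$ on $[-4,5]$. By (\ref{calc}) and Lemma \ref{lemmult},
\begin{equation}\label{loc}
\|\Op(g)v-v\|\ll h.
\end{equation}
With $D$ as in Lemma \ref{lemcl}, the functions $gD^j$ are symbols for $j=-1,0,1$. Put $Q_j=V_r\Op(gD^j)$. Since $V_r$ quantises $\Phi_r$, we have
$$[f(P),V_r]=V_r\Op(E\circ\Phi_r-E)+O(h).$$
Lemma \ref{lemcl} and (\ref{calc}) therefore give
$$[f(P),Q_j]=\lambda Q_{j+1}+O(h)\qquad(j=-1,0).$$
The operators
$$Q_j(u)=e^{2\pi iuMf(P)}\,Q_j\,e^{-2\pi iuMf(P)}\qquad(0\le u\le1)$$
thus have norm $O(1)$, and satisfy
$$Q_j'(u)=2\pi iM\lambda\,Q_{j+1}(u)+O(hM)\qquad(j=-1,0).$$
As $\lambda\ge h$, the case $j=0$ shows that $Q_0(u)=Q_0+O(M\lambda)$. Inserting this in the case $j=-1$ and integrating, we obtain
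\begin{equation}\label{taylor}
Q_{-1}(1)-Q_{-1}=2\pi iM\lambda\,Q_0+O\big((M\lambda)^2+hM\big).
\end{equation}
On the other hand $e^{-2\pi iMf(P)}=U_{2\pi hM}$, so (\ref{inv}) shows that
$$\langle Q_{-1}(1)v,v\rangle-\langle Q_{-1}v,v\rangle\ll hM.$$
Comparing this with (\ref{taylor}), and using (\ref{lam}) and (\ref{loc}), we conclude that
$$\langle V_rv,v\rangle=\langle Q_0v,v\rangle+O(h)\ll M\lambda+h/\lambda\ll T^{-\eta/4}.$$
For large $T$ this contradicts (\ref{good}), because $\sigma_r\gg T^{-\gamma/2}$ and $\gamma<\eta/4$.
\end{proof}

\section{Diagonal contribution}\label{sec5}
Put $T_0=T(\log T)^{-20}$. We first dispose of the fractions that lie close to a power of $e^{2\pi/\alpha}$ without being equal to one.

\begin{lem}\label{lemnear}
As $T\to\infty$ one has
$$\sum_{\substack{a,b\le T_0,\ (a,b)=1\\(a,b)\notin\mathcal{Q}}}\frac{d(a)d(b)}{\sqrt{ab}}\,\Ker\big(\log(a/b)\big)=o(1).$$
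\end{lem}
\begin{proof}
Consider a box $A\le a<2A$, $B\le b<2B$, where $A,B\le T_0$ are powers of $2$. The numbers $\log(a/b)$ attached to its coprime pairs are $(4AB)^{-1}$-separated. By (\ref{sep}), the sum of $\Ker(\log(a/b))$ over these pairs is $O(1+AB/T)$. A box with $AB\le T$ therefore contributes $O((AB)^{-1/4})$.

Suppose that $AB>T$. By (\ref{dyad}), the sum of $\Ker(\log(a/b))$ over either variable, with the other fixed, is $O(1)$. Since $\sum_{a<2A}d(a)^4\ll A(\log T)^{15}$, H\"older's inequality with exponents $2,4,4$ bounds the contribution of the box by
$$\ll(AB)^{-1/2}(AB/T)^{1/2}(AB)^{1/4}(\log T)^{15/2}\ll(\log T)^{-5/2}.$$
There are $O((\log T)^2)$ such boxes.

It follows that, for any $H\ge1$, the terms with $ab>H$ contribute $O(H^{-1/5}+(\log T)^{-1/2})$. For fixed $H$, each of the finitely many remaining terms tends to zero, because $(a,b)\notin\mathcal{Q}$. Now let $H\to\infty$.
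\end{proof}

For fixed $0<\eta<1$ we define
$$S_1(t)=\sum_{n\le T^{1-\eta}}\frac{d(n)}{n^{1/2+it}},\qquad S_2(t)=\sum_{T^{1-\eta}<n\le T_0}\frac{d(n)}{n^{1/2+it}},$$
$$S_3(t)=\sum_{n>T_0}\frac{d(n)\rho(2\pi n/t)}{n^{1/2+it}}.$$

\begin{prop}\label{prop2}
There is a constant $C$, independent of $\eta$, such that
\begin{align*}
\Av(|S_1|^2)&=\Big(\frac{(1-\eta)^4I_\phi\,\mathfrak{S}(\alpha,\beta)}{4\pi^2}+o(1)\Big)(\log T)^4,\\
\Av(|S_2|^2)&\le(C\eta+o(1))(\log T)^4,\\
\Av(|S_3|^2)&\ll(\log T)^3(\log\log T)^2.
\end{align*}
\end{prop}
\begin{proof}
For $j=1,2$, expand the square and extract the greatest common divisor $g$ of the two variables. This gives
$$\Av(|S_j|^2)=\sum_{(a,b)=1}\frac{\Av\big((a/b)^{it}\big)}{\sqrt{ab}}\sum_g\frac{d(ag)d(bg)}g,$$
where $ag$ and $bg$ both lie in the range of summation of $S_j$. We have $d(ag)d(bg)\le d(a)d(b)d(g)^2$, and each dyadic block of $g\le T$ contributes $O((\log T)^3)$ to $\sum d(g)^2/g$. The inner sum is therefore $O(d(a)d(b)(\log T)^4)$. By Lemmata \ref{lemK} and \ref{lemnear}, the pairs outside $\mathcal{Q}$ contribute $o((\log T)^4)$.

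For $(a,b)\in\mathcal{Q}$ we have exactly $\Av((a/b)^{it})=(a/b)^{i\beta}\Av(1)$, and the series $\sum_{\mathcal{Q}}d(a)d(b)(ab)^{-1/2}$ converges. When $j=2$ the variable $g$ ranges over $O(1+\eta\log T)$ dyadic blocks, which gives the second assertion.

When $j=1$ we compare Euler factors to obtain
$$\sum_{g\ge1}\frac{d(ag)d(bg)}{g^z}=\frac{\zeta(z)^4}{\zeta(2z)}\prod_{p^k\|ab}\Big(1+k\,\frac{p^z-1}{p^z+1}\Big).$$
The factor multiplying $\zeta(z)^4$ is a Dirichlet series that converges absolutely for $\Re z>1/2$. Since $24\zeta(2)=4\pi^2$, it follows for fixed $a,b$ that
$$\sum_{g\le Y}\frac{d(ag)d(bg)}g\sim\frac{(\log Y)^4}{4\pi^2}\prod_{p^k\|ab}\Big(1+k\,\frac{p-1}{p+1}\Big)\qquad(Y\to\infty).$$
The first assertion follows from (\ref{sing}) by dominated convergence.

Finally, for $t\le3T$ only $n\le T$ occur in $S_3$, and the weights
$$W_0(s)\,\rho\big(2\pi m/(Ts)\big)\,\rho\big(2\pi n/(Ts)\big)$$
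are bounded in $C^2$. By Lemma \ref{lemK} and the symmetry in $m$ and $n$,
$$\Av(|S_3|^2)\ll\sum_{T_0<m\le T}\frac{d(m)^2}m\sum_{T_0<n\le T}\Ker\big(\log(m/n)\big).$$
Each variable ranges over $O(\log\log T)$ dyadic blocks, so (\ref{dyad}) gives the last assertion.
\end{proof}

\section{The mollified moments}\label{sec6}
Fix $0<\theta<1/2$, put $\eta=1/2-\theta$, and recall (\ref{moll}).

\begin{lem}\label{lemshort}
Let $c(k)$ be supported on $k\ll T^{2-\eta}$, with $c(1)=1$ and $c(k)\ll k^\varepsilon/\log T$ for $k>1$. Then
$$\Av\Big(\sum_kc(k)k^{-1/2-it}\Big)=I_\phi+O(1/\log T).$$
\end{lem}
\begin{proof}
The term $k=1$ gives $\Av(1)$. By Lemma \ref{lemK}, the terms with $Y\le k<2Y$ and $k>1$ contribute
$$\ll Y^{-1/2+\varepsilon}(1+Y/T)/\log T.$$
Now sum over the powers of two $Y\ll T^{2-\eta}$.
\end{proof}

\begin{prop}\label{prop3}
One has
$$\Av(\zeta\Mo)=I_\phi+O(1/\log T)\qquad\text{and}\qquad\Av(\zeta^2\Mo^2)=I_\phi+O(1/\log T).$$
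\end{prop}
\begin{proof}
The first formula is essentially in \cite{LR}, and we prove both together. By (\ref{mvt}) we have $\Av(|\Mo|^2)\ll(\log T)^2$. For $1<k\le X$ we have
\begin{equation}\label{Lambda}
\sum_{m\mid k}\mu(m)\Big(1-\frac{\log m}{\log X}\Big)=\frac{\Lambda(k)}{\log X}.
\end{equation}

For $T/2\le t\le3T$ one has $\zeta(1/2+it)=\sum_{n\le3T}n^{-1/2-it}+O(T^{-1/2})$ by \cite[Theorem 4.11]{Ti}. The product of this sum with $\Mo$ has coefficients satisfying the hypotheses of Lemma \ref{lemshort}. Indeed, this follows from (\ref{Lambda}) when $k\le X$, and from the divisor bound and $\log T\ll k^\varepsilon$ when $k>X$. This proves the first formula.

For the second, apply Lemma \ref{lemAFE} with $x=T^{1+\eta}$. The error term contributes $O(T^{-1/4}(\log T)^2)$. The product of $\Mo^2$ with the first sum of that lemma has length at most $2xX^2\ll T^{2-\eta}$. Its coefficients up to $X$ are those of $(\zeta\Mo)^2$, so by (\ref{Lambda}) and the divisor bound Lemma \ref{lemshort} applies again. This part contributes $I_\phi+O(1/\log T)$.

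It remains to bound
$$R=\Av\Big(\chi^2\Mo^2\sum_m\frac{d(m)\rho(m/y)}{m^{1/2-it}}\Big),\qquad y=\frac{T^{1-\eta}}{4\pi^2}\Big(\frac tT\Big)^2.$$
Here only $m\le T^{1-\eta}$ occur. Write $\Mo(t)^2=\sum_nb_nn^{-it}$. Then $b_n$ is supported on $n\le X^2\le T^{1-\eta}$, and $|b_n|\le d(n)n^{-1/2}$. By (\ref{mellin}) with $c=1/\log T$,
$$R=\frac1{2\pi i}\int_{(c)}\Big(\frac{T^{1-\eta}}{4\pi^2}\Big)^z\Av_{W_z}\Big(\chi^2\sum_{m\le T^{1-\eta}}\frac{d(m)\,m^{it}}{m^{1/2+z}}\sum_nb_nn^{-it}\Big)G(z)\frac{dz}z,$$
where $W_z(s)=W_0(s)s^{2z}$. We have $\|W_z\|_{C^3}\ll(1+|z|)^3$, and both coefficient sequences have $\ell^2$-norm $O((\log T)^2)$. Proposition \ref{prop1} with the lower sign gives $R\ll T^{-\delta}(\log T)^5$.
\end{proof}

\emph{Proof of Theorem \ref{thm1}.} The function $Y(t)=\Re\big(\zeta(1/2+it)\Mo(t)\big)$ vanishes whenever $\zeta(1/2+it)$ does. By Proposition \ref{prop3} we have $\Av(Y)=I_\phi+o(1)$. By the same proposition and Lemma \ref{lemLR},
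$$\Av(Y^2)=\tfrac12\Av(|\zeta\Mo|^2)+\tfrac12\Re\Av(\zeta^2\Mo^2)\le1+\frac1{2\theta}+o(1).$$
Since $0\le\phi\le1$, Cauchy's inequality gives $\Av(Y)^2\le P_{\alpha,\beta}(N)\Av(Y^2)$. Therefore
$$\liminf_{N\to\infty}P_{\alpha,\beta}(N)\ge\frac{2\theta}{1+2\theta}\,I_\phi^2.$$
Letting $\theta\to1/2$ and $I_\phi\to1$ completes the proof.\qed

\section{The fourth moment}\label{sec7}
\emph{Proof of Theorem \ref{thm2}.} Fix $0<\eta<1$, and let $S_1,S_2,S_3$ be as in Section \ref{sec5}. On the critical line $|\chi|=1$ and $|\zeta|^2=\overline\chi\zeta^2$. Lemma \ref{lemAFE} with $x=y=t/2\pi$ thus shows, for $T/2\le t\le3T$, that
$$|\zeta(1/2+it)|^2=2\Re\big(\overline\chi(S_1+S_2+S_3)\big)+O(T^{-1/4}).$$
Put $Y_1=2\Re(\overline\chi S_1)$. Minkowski's inequality and Proposition \ref{prop2} give
\begin{equation}\label{mink}
\big|\Av(|\zeta|^4)^{1/2}-\Av(Y_1^2)^{1/2}\big|\le\big(2\sqrt{C\eta}+o(1)\big)(\log T)^2.
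\end{equation}
Moreover,
$$\Av(Y_1^2)=2\Av(|S_1|^2)+2\Re\Av\big(\chi^2\overline{S_1}^{\,2}\big).$$
The last term is $O(T^{-\delta}(\log T)^4)$, by Proposition \ref{prop1} with the upper sign. Hence Proposition \ref{prop2} yields
$$\Av(Y_1^2)=\Big(\frac{(1-\eta)^4I_\phi\,\mathfrak{S}(\alpha,\beta)}{2\pi^2}+o(1)\Big)(\log T)^4.$$
We insert this in (\ref{mink}), and let first $N\to\infty$ and then $\eta\to0$. The result is
$$\sum_n\phi(n/N)|\zeta(1/2+it_n)|^4=\Big(\frac{I_\phi\,\mathfrak{S}(\alpha,\beta)}{2\pi^2}+o(1)\Big)N(\log N)^4.$$

The indicator function of $(1,2]$ lies between two finite sums of dilates of admissible functions $\phi$, whose integrals are as close to $1$ as we please. Since the summands are non-negative, the same formula holds for the sum over $N<n\le2N$, with $I_\phi$ replaced by $1$. Summing over dyadic ranges proves the theorem.\qed

\end{document}
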